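\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\d{\,\mathrm{d}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\th{\vartheta}
\def\L{\mathcal{L}}
\def\P{\mathcal{P}}
\def\T{\mathcal{T}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\X{\mathcal{X}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\div{\operatorname{div}}
\def\jv{\langle v\rangle}
\newcommand{\av}[1]{\langle #1\rangle_y}

\begin{document}

\title[Self-sustained oscillations of the Boltzmann equation]{The Boltzmann equation with nondissipative Maxwell walls: steady states for arbitrary wall temperature, instability and self-sustained oscillations}
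\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hard sphere Boltzmann equation, without external force, in a periodic channel. The walls are at rest, have a time-independent temperature, and obey Maxwell's reflection law with any accommodation coefficient in $(0,1]$. We prove that the gas need not tend to a steady state: for suitable sinusoidal wall temperatures there are nonnegative solutions which are periodic and not constant in time. We work with thin channels and a mean free path proportional to the square of the width. In this regime we construct a locally unique steady state for every smooth positive wall temperature, however large its variation. On bounded sets, its unstable eigenvalues converge to those of Rott's equation of thermoacoustics. For large temperature ratios this makes the steady state nonlinearly unstable, and the periodic solutions arise by a Hopf bifurcation.
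\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The description of the problem}

A gas of hard spheres fills the gap between two parallel plates at rest. Both plates have the temperature $T(x)>0$, a smooth function of $x\in\mathbb T=\R/2\pi\mathbb Z$. We write $\eps$ for the width of the gap and $k\eps^2$ for the mean free path, and we measure the distance $y$ to the lower plate in units of $\eps$. The density $F(t,x,y,v)$ then solves, in $\Omega=\mathbb T\times(0,1)$,
\begin{equation}\tag{BE}\label{BE}
\partial_tF+\T F=\frac1{k\eps^2}Q(F,F),\qquad \T=v_1\partial_x+\frac1\eps v_2\partial_y .
\end{equation}
The collision operator is
\[
Q(F,H)=\iint_{\R^3\times\mathbb S^2}|(v-v_*)\cdot\omega|\big(F(v')H(v_*')-F(v)H(v_*)\big)\d\omega\d v_* ,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Its gain part is denoted by $Q^+$. Let $n$ be the outer normal and $\alpha\in(0,1]$ the accommodation coefficient. For $v\cdot n<0$ we impose Maxwell's condition
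\begin{equation}\tag{MR}\label{MR}
F(v)=(1-\alpha)F(v_1,-v_2,v_3)+\alpha M_w\int_{u\cdot n>0}F(u)|u_2|\d u,\qquad M_w=\frac{e^{-|v|^2/2T}}{2\pi T^2}.
\end{equation}
All our solutions are mild solutions, bounded by a Gaussian and even in $v_3$.

\subsection{Nondissipative walls and the trend to a steady state}

If $T$ is constant, the entropy relative to the wall Maxwellian is a Lyapunov functional. If $T$ is not constant, no single Maxwellian fits the whole wall, and the boundary terms in the entropy and in the $L^2$ energy lose their sign. Jiang, Luo and Wu \cite{JLW} call a boundary with this defect \emph{nondissipative}. It is the main difficulty in their study of Knudsen layers when the wall and the gas are not close to each other.

For small variations of the wall temperature the loss of sign is harmless: there is a steady state, and it is stable \cite{EGKM}. The underlying question is whether a gas enclosed by motionless walls with a fixed temperature always settles down. We show that it does not.

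\subsection{Toolbox}

\subsubsection{Notations}
Put $\jv=(1+|v|^2)^{1/2}$, $\xi=v/\sqrt T$, and
\[
M(x,v)=T^{-1}(2\pi T)^{-3/2}e^{-|\xi|^2/2}.
\]
This Maxwellian has pressure $1$ and satisfies \eqref{MR}. Let $\L R=-Q(M,R)-Q(R,M)=\nu R-KR$, where $\nu\sim\jv$ is the collision frequency. A function is \emph{microscopic} if its moments against $1,v,|v|^2$ vanish. We write $R=\P R+R^\perp$ with $R^\perp$ microscopic and
\begin{equation}\label{P}
\P R=M\Big(p+m_1v_1+m_2v_2+\th\,\frac{|\xi|^2-5}2\Big).
\end{equation}
Thus $p=\frac13\int|v|^2R\d v$, $m_i=\int v_iR\d v$ and $\int R\d v=(p-\th)/T$. The total mass is $[R]=\int_{\Omega\times\R^3}R$, and $\av{\cdot}$ is the mean over $y\in(0,1)$.

Let $A_{ij}=\xi_i\xi_j-\frac13|\xi|^2\delta_{ij}$ and $B_i=\frac12\xi_i(|\xi|^2-5)$. By scaling, $\L(Mg)=T^{-1/2}M\mathbf Lg$, where $\mathbf L$ is a fixed operator acting on functions of $\xi$. Put $\hat A=\mathbf L^{-1}A$ and $\hat B=\mathbf L^{-1}B$. With $\E$ denoting the standard Gaussian mean, define
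\[
\mu=\E[A_{12}\hat A_{12}],\quad \kappa=\E[B_1\hat B_1],\quad a=k\mu T^{3/2},\quad b=\tfrac25k\kappa T^{3/2},\quad \mathrm{Pr}=\frac ab=\frac{5\mu}{2\kappa}.
\]

Constants may depend on $T,k,\alpha$ but not on $\eps$, which is always taken small. We shall also use the temperatures $T_s=1-s+sT$, $0\le s\le1$. The estimates of Sections 2--4 are uniform in $s$, provided that $\mathcal Z=\{0\}$ in Lemma \ref{L-inv}.

\subsubsection{Function spaces}
Let $T_*=2\max(1,\max T)$, and
\[
G=e^{-|v|^2/2T_*},\qquad W=M+\eps^4G .
\]
Since $M/W\le\min(1,C\eps^{-4}e^{-c|v|^2})$, we have
\begin{equation}\label{dW}
|\partial_x\log W|\lesssim\min\big(\jv^2,|\log\eps|\big).
\end{equation}
We set $(R,H)=\int R\bar HW^{-1}\d v$, $|R|_0^2=(R,R)$ and $|R|_\pm=|\jv^{\pm1/2}R|_0$. The $L^2(\Omega)$ norms of $|R|_0$ and $|R|_\pm$ are $\|R\|$ and $\|R\|_\pm$. The space $\X$ has the norm $\|R\|_\infty=\sup|R|W^{-2/3}$. As a set it consists of the functions that are $O(G^{2/3})$, so it does not depend on $s$.

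\subsubsection{Energy functionals}
On the walls write $R=jM_w+R^\partial$, where $j$ is the outgoing mass flux. Then \eqref{MR} says that $R^\partial(v)=(1-\alpha)R^\partial(v_1,-v_2,v_3)$ for incoming $v$. Define
\[
|R^\partial|_\partial^2=\int_{\partial\Omega}\int_{v\cdot n>0}\frac{|v_2||R^\partial|^2}{W},\qquad
\D^2=\frac{\|R^\perp\|_+^2}{\eps^2}+\frac{|R^\partial|_\partial^2}{\eps}.
\]
Sources are measured by $|S|_*=|\P S|_0+\eps|S^\perp|_-$ and by its $L^2(\Omega)$ norm $\|S\|_*$.

\subsubsection{Rott's equation}
The linear acoustics of a thin channel is described by the following system for $p(x)$, $m(x,y)$, $\th(x,y)$, with $m=\th=0$ on the walls:
\begin{equation}\label{TC}
\left\{\begin{aligned}
zm+p'-a\,\partial_y^2m&=m^0,\\
z(\th-\tfrac25p)+T'm-b\,\partial_y^2\th&=\th^0-\tfrac25p^0,\\
z(p-\av\th)+T\av m'&=\av{p^0-\th^0}.
\end{aligned}\right.
\end{equation}
Let $H_a$ solve $(z-a\partial_y^2)H_a=1$ and vanish on the walls, and define $H_b$ likewise. Without sources, $m=-p'H_a$ and $\av\th=\frac25zp\av{H_b}+T'p'\av{H_aH_b}$. So \eqref{TC} reduces to Rott's equation \cite{Rott}
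\begin{equation}\label{Rott}
\big(\av{H_a}p'\big)'+z\frac{T'}T\av{H_aH_b}\,p'=\frac zT\Big(1-\frac25z\av{H_b}\Big)p .
\end{equation}
We call $z\in\C\setminus(-\infty,0]$ a \emph{Rott eigenvalue} if \eqref{Rott} has a nonzero solution on $\mathbb T$.

\subsection{Main results}

\subsubsection{Steady states and their spectrum}

\begin{theorem}\label{T1}
Let $\alpha\in(0,1]$, $k>0$, and let $T\in C^\infty(\mathbb T)$ be any positive function. There is $c_0>0$ such that, for all small $\eps$, \eqref{BE}--\eqref{MR} has exactly one steady solution $F^\eps$ with $[F^\eps]=[M]$ and $\|F^\eps-M\|_\infty\le c_0\eps$. It is nonnegative, $\|F^\eps-M\|_\infty=o(\eps)$, and
\[
\int v_1F^\eps\d v=\eps^2kc_\alpha T^{-1/2}T'\,(1-6y+6y^2)+O(\eps^{5/2})\quad\text{in }L^2(\Omega),
\]
where $c_\alpha$ is the thermal creep coefficient defined in \eqref{creep}.
\end{theorem}

We call $z$ an \emph{eigenvalue of $F^\eps$} if some nonzero $R\in\X$ with $[R]=0$ satisfies \eqref{MR} and
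\[
zR+\T R=(k\eps^2)^{-1}\big(Q(F^\eps,R)+Q(R,F^\eps)\big).
\]

\begin{theorem}\label{T2}
Under the assumptions of Theorem \ref{T1}:
\begin{enumerate}
\item a compact subset of $\{\Re z\ge0\}$ that contains no Rott eigenvalue contains no eigenvalue of $F^\eps$ when $\eps$ is small;
\item every Rott eigenvalue with positive real part is the limit of eigenvalues of $F^\eps$ as $\eps\to0$.
\end{enumerate}
\end{theorem}

\subsubsection{Instability and self-sustained oscillations}

\begin{theorem}\label{T3}
Let $T=\tau+\sin^2x$ and $\alpha\in(0,1]$. Assume that $0<\tau<\tau_0$, $0<k<k_0(\tau)$ and $0<\eps<\eps_0(\tau,k,\alpha)$, for suitable positive thresholds.
\begin{enumerate}
\item $F^\eps$ has an eigenvalue with positive real part. Moreover, there is a nonnegative solution $F\not\equiv F^\eps$ of \eqref{BE}--\eqref{MR} on $-\infty<t\le0$ such that $\|F(t)-F^\eps\|_\infty\to0$ as $t\to-\infty$.
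\item There are sequences $s_j\to s_0\in(0,1)$ and $\omega_j\to\omega_0>0$ such that \eqref{BE}--\eqref{MR}, with the time-independent wall temperature $1-s_j+s_jT$, has a nonnegative solution $F_j$ which is $2\pi/\omega_j$-periodic and not constant in $t$. The $F_j$ converge in $\X$, uniformly in $t$, to the steady state for $T_{s_0}$.
\end{enumerate}
\end{theorem}

\begin{remark}[Failure of the trend to a steady state]
By (1), $F^\eps$ is unstable under nonnegative perturbations of the same mass, even if the data are measured in $\X$ and the solution in $L^1$. By (2), there is in general no functional that decreases strictly along all nonstationary solutions.
\end{remark}

\begin{remark}[Scope]
Lemma \ref{L-Kr} gives an instability criterion for all even profiles. It can hold only if $\max T/\min T$ is large. We do not determine the stability of the periodic solutions. Nor do we treat other collision kernels, or a fixed width with vanishing mean free path.
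\end{remark}

\subsection{Methodology and novelties}

{\bf (I) Choice of the weight.} In $L^2(M^{-1})$ the walls are dissipative, but transport produces a term of size $|T'||v|^3$. The weight $W$ reduces this term to $|\log\eps|\jv$, while collisions and walls remain dissipative up to powers of $\eps$. No bound on $\max T/\min T$ is needed.

{\bf (II) Resolvent bounds without smallness.} The energy method gives only $\D\lesssim\|R\|+\|S\|_*$. By Theorem \ref{T3}, the term $\|R\|$ cannot be absorbed. Nor does $\D$ give any regularity in $x$ at the scale of the channel length. We recover compactness from a triangular structure. The mean flux and the pressure are compact. The mean flux controls the momentum through a Stokes problem in the strip. Momentum and pressure then control the temperature. The resulting bound gives Theorem \ref{T1} at $z=0$, with the help of a Knudsen layer, and Theorem \ref{T2} at $z\ne0$.

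{\bf (III) The sign of the growth rate.} For hard spheres and small $k$, the driving term in Rott's equation has the sign of $1-\sqrt{\mathrm{Pr}}$. We prove $\mathrm{Pr}<1$ by two complementary variational bounds.

{\bf (IV) Hopf bifurcation.} Theorem \ref{T2} says nothing about eigenvalues that escape to infinity as $\eps\to0$. We therefore cannot check simplicity, transversality or nonresonance. We use instead analyticity in $s$, the first loss of stability, and an $\mathbb S^1$-equivariant degree.

\subsection{Historical remarks}

The linear Knudsen layer was solved in \cite{BCN,CGS}; see \cite{HW,JLW} for pointwise theories with reflecting walls. For isothermal diffuse walls, convergence to equilibrium for large data is proved in \cite{AN97}. Steady states with non-isothermal walls go back to Guiraud \cite{Gui}. Their uniqueness and stability for small temperature variations are proved in \cite{EGKM,DHWZ}, and recent perturbative results include \cite{Med,CZ,KS}. Arkeryd and Nouri \cite{AN00} construct large $L^1$ steady states depending on one space variable, and do not study their stability. The ghost effect is derived in \cite{EGMW} under a smallness condition on the gradient of the wall temperature.

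Bifurcations of steady Boltzmann solutions are known with moving walls \cite{AN06} and with gravity \cite{AEMN}. Time-periodic solutions are known when the wall temperature itself oscillates \cite{DWZ}. We know of no earlier proof of instability, or of periodic motion, caused by a steady wall temperature alone.

The physical mechanism is classical: it is that of Taconis oscillations. Equation \eqref{Rott} was derived formally from the Navier--Stokes equations by Rott \cite{Rott}. The computation in Lemma \ref{L-Kr} is in substance that of Kramers \cite{Kra} and Rott. The $L^2$--$L^\infty$ argument follows Guo \cite{Guo}, and the use of elliptic test functions follows \cite{EGKM}. Lemma \ref{L-top} is a case of the index of \cite{CMY,Ize}.

\subsection{Organization of the paper}

Section 2 states the auxiliary lemmas. Section 3 treats the linear problem. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 4, 5 and 6. Section 7 contains the proofs of the lemmas of Section 2.

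\section{Preliminaries}

\subsection{Properties of the collision operator}

\begin{lemma}\label{L-col}
The following hold uniformly in $x$ and $\eps$.
\begin{enumerate}
\item Let $w$ be $W^{1/2}$, $W^{2/3}$, or $M^\theta$ with $0<\theta<1$. The kernel of $w^{-1}Kw$, and that of its gain part, are bounded by
\[
\mathbf k(v,u)=\frac C{|v-u|}\exp\Big(-c|v-u|^2-c\frac{(|v|^2-|u|^2)^2}{|v-u|^2}\Big),\qquad\int\mathbf k\d u\lesssim\jv^{-1}.
\]
\item If $H$ is microscopic, then $|(H,\P R)|\lesssim\eps^2|H|_-|R|_0$. Moreover,
\[
\Re(\L R,R)\ge c|R^\perp|_+^2-C\eps^2|R^\perp|_+|R|_0 .
\]
\item $\|\jv^{-1}Q(F,H)\|_\infty\lesssim\|F\|_\infty\|H\|_\infty$, and likewise for $Q^+$. Also $|Q(F,H)|_-\lesssim|F|_+|H|_+$ and $|F|_+\lesssim\|F\|_\infty$.
\item $M\hat A$, $M\hat B$ and their $x$-derivatives are $O(M^\theta)$ for every $\theta<1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L-Pr}
$\mathrm{Pr}\le512/(225\pi)<1$.
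\end{lemma}

\subsection{The transport operator}
Let $R=\G_zH$ denote the solution of $k\eps^2(z+\T)R+\nu R=H$ with \eqref{MR}.

\begin{lemma}\label{L-G}
For $\Re z\ge-1$, $\G_z$ is well defined and $\|\G_zH\|_\infty\lesssim\|\jv^{-1}H\|_\infty$. For each $\eta>0$ there are $C_\eta$ and finitely many $\psi_i\in C_c(\R^3)$, independent of $\eps$ and $z$, such that
\begin{equation}\label{KGK}
\|K\G_zKR\|_\infty\le(\eta+Ce^{-c/\eps})\|R\|_\infty+C_\eta\,\eps^{-3/2}\sum_i\Big\|\int R\psi_i\d v\Big\|_{L^2(\Omega)} .
\end{equation}
For fixed $\eps$, the operator $I-t(\G_zK)^3-J$ is Fredholm of index zero on $\X$ whenever $0\le t\le1$ and $\|J\|_{\X\to\X}\le\frac14$. Also $\|(\G_zK)^3\|_{\X\to\X}\le\frac14$ for large $|z|$. For the temperatures $T_s$, $\G_z$ is analytic in $(z,s)$.
\end{lemma}

\subsection{The Knudsen layer}

\begin{lemma}\label{L-KL}
Let $T$ be constant, $\frac12<\theta<1$ and $\sigma_0>0$. Let $S(Y,v)$ and $g(v)$ be odd in $v_1$, with $S$ microscopic, $|S|\le\jv M^\theta e^{-\sigma_0Y}$ and $|g|\le M^\theta$. Then the problem
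\[
v_2\partial_Y\Phi+\L\Phi=S\quad(Y>0),\qquad\Phi(0,v)=(1-\alpha)\Phi(0,v_1,-v_2,v_3)+g\quad(v_2>0)
\]
has a unique solution $\Phi=m_wv_1M+\Psi$ such that $m_w$ is constant and $M^{-\theta}\Psi$ is bounded and decays exponentially in $Y$. One has $|m_w|\le C$ and $|\Psi|\le Ce^{-\sigma Y}M^\theta$, with $C,\sigma>0$ locally uniform in $T$.
\end{lemma}

\subsection{A topological lemma}

\begin{lemma}\label{L-top}
Let $e^{i\phi}$ act on a finite sum $\C^d=\bigoplus_{n\ge1}\C^{d_n}$ by $\zeta_n\mapsto e^{in\phi}\zeta_n$. Let $D$ be a closed rectangle, $\mathbb S$ a sphere centred at $0\in\C^d$, and $f:D\times\mathbb S\to\C^d$ a continuous equivariant map. Suppose that on $\partial D\times\mathbb S$ it is homotopic, through nonvanishing equivariant maps, to $(\lambda,\zeta)\mapsto(E_n(\lambda)\zeta_n)_n$, where $E_n:\partial D\to GL(d_n,\C)$. If the winding numbers of the $\det E_n$ are all nonnegative and not all zero, then $f$ has a zero.
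\end{lemma}

\section{Uniform estimates for the linear problem}

In this section $z$ stays in a bounded subset of $\{\Re z\ge0\}$. We first consider solutions $R\in\X$ of
\begin{equation}\label{lin}
zR+\T R+(k\eps^2)^{-1}\L R=S
\end{equation}
with \eqref{MR}, where $\jv^{-1}S\in\X$.

\subsection{The energy estimate}

\begin{lemma}\label{L-en}
$\D\lesssim\|R\|+\|S\|_*$.
\end{lemma}

\begin{proof}
Multiply \eqref{lin} by $\bar R/W$, integrate, and take the real part. By Lemma \ref{L-col}(2), the collision term is at least $c\eps^{-2}\|R^\perp\|_+^2-C\|R\|^2$, and the source term is $O(\|S\|_*(\|R\|+\D))$. By \eqref{dW}, the transport in $x$ contributes
\[
\Big|\frac12\int v_1\partial_x\log W\,\frac{|R|^2}W\Big|\lesssim\|R\|^2+|\log\eps|\,\|R^\perp\|_+^2 .
\]
The transport in $y$ contributes $(2\eps)^{-1}$ times
\[
\alpha(2-\alpha)|R^\partial|_\partial^2+2\alpha\Re\int_{\partial\Omega}\bar j\int_{v\cdot n>0}|v_2|R^\partial\frac{M_w}W .
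\]
Since $R^\partial$ has no outgoing flux and $(W-M)/\sqrt W\le\eps^2\sqrt G$, the last term is $O(\eps^2\|j\|_{L^2}|R^\partial|_\partial)$. Hence
\[
\D^2\lesssim\|R\|^2+\|S\|_*^2+\eps^3\|j\|_{L^2}^2 .
\]
To bound $j$, use the multiplier $(2y-1)v_2\mathbf 1_{|v|\le1}\bar R/W$. It gives
\[
\frac1\eps\int_{\partial\Omega}\int_{|v|\le1}v_2^2|R|^2\lesssim\eps^{-2}\big(\|R\|^2+\|S\|_*^2\big).
\]
Therefore $\|j\|_{L^2}^2\lesssim|R^\partial|_\partial^2+\eps^{-1}(\|R\|^2+\|S\|_*^2)$, and the lemma follows.
\end{proof}

\subsection{Compactness}

A sequence of sources is called \emph{negligible} as $\eps\to0$ if $\|S\|_*$ is bounded and $\|y(1-y)S\|_*\to0$. Splitting off thin strips along the walls shows that then
\begin{equation}\label{negl}
\int_\Omega|S|_*|\varphi|\le o(1)\big(\|\varphi\|_{L^2}+\|\partial_y\varphi\|_{L^2}\big)\quad\text{for all }\varphi .
\end{equation}

\begin{lemma}\label{L-cpt}
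Consider solutions of \eqref{lin} along a sequence $\eps\to0$, with $z$ convergent and $\|R\|$ bounded. Assume that $S-U$ is negligible, where $U=M(p^0+m^0v_1+\frac12\th^0(|\xi|^2-5))$ is fixed and smooth.
\begin{enumerate}
\item Every weak limit of $(p,m_1,m_2,\th)$ has $m_2=0$ and $\partial_yp=0$, and $(p,m_1,\th)$ solves \eqref{TC}.
\item If $U=0$ and $(p,m_1,m_2,\th)\rightharpoonup0$, then $\|R\|_+\to0$.
\end{enumerate}
When $U=0$, the temperature may run through a convergent sequence of the $T_s$.
\end{lemma}

\begin{proof}
By Lemma \ref{L-en}, $\D$ is bounded. In this proof $\nabla=(\eps\partial_x,\partial_y)$, and $\div$, $\Delta$ and the Sobolev norms are built from this gradient. Indices run over $1,2$, and $m=(m_1,m_2)$.

{\bf Step 1. Moment equations.} The fluxes
\[
\Pi_{ij}=\eps^{-1}T\int A_{ij}R\d v,\qquad q_i=\eps^{-1}T^{3/2}\int B_iR\d v
\]
are bounded in $L^2(\Omega)$. The moments of \eqref{lin} against $1$, $v_i$ and $\frac12(|v|^2-5T)$ are
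\begin{align}
z(p-\th)/T+\eps^{-1}\div m&=S_1,\label{c1}\\
zm+\eps^{-1}\nabla p+\div\Pi&=S_2,\label{c2}\\
z(\tfrac52\th-p)+\tfrac52T'm_1+\div q&=S_3,\label{c3}
\end{align}
where $S_1,S_2,S_3$ are the corresponding moments of $S$. By \eqref{MR}, $m_2=0$ on the walls.

Next test \eqref{lin} with $k\eps T^{3/2}\hat A_{ij}\Phi_{ij}$ and with $k\eps T^2\hat B_i\Phi_i$, for arbitrary $\Phi\in H^1(\Omega)$. Lemma \ref{L-col}(4) allows this. The collision terms are $\int\Pi:\Phi$ and $\int q\cdot\Phi$. In the boundary terms $jM_w$ drops out, because $\E[\xi_2\hat A]=\E[\xi_2\hat B]=0$. These terms are therefore $O(\sqrt\eps)\|\Phi\|_{H^1}$. The terms containing $z$, $R^\perp$, $U$ or $\nabla T$ are $O(\eps)\|\Phi\|_{H^1}$, and $S-U$ is covered by \eqref{negl}. We compute the remaining transport term from \eqref{P} and isotropy, and obtain
\begin{align}
\int\Pi:\Phi&=\int a\,m_i\big(\nabla_j\Phi_{ij}+\nabla_j\Phi_{ji}-\tfrac23\nabla_i\Phi_{jj}\big)+o(1)\|\Phi\|_{H^1},\label{c4}\\
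\int q\cdot\Phi&=\frac52\int b\,\th\div\Phi+o(1)\|\Phi\|_{H^1}.\label{c5}
\end{align}
The $o(1)$ is uniform in $\Phi$.

{\bf Step 2. Proof of (1).} Multiplying \eqref{c1} and \eqref{c2} by $\eps$ gives $m_2=0$ and $\partial_yp=0$ in the limit. The mean of \eqref{c1} over $y$ gives the third equation of \eqref{TC}. Let $\varphi$ be smooth and vanish on the walls. By \eqref{c2} and \eqref{c4}, the limit satisfies
\[
\int m_1(z\varphi-a\partial_y^2\varphi)-\int p\,\partial_x\varphi=\int m^0\varphi .
\]
The choice $\varphi=y(1-y)\varphi_0(x)$ shows that $p'\in L^2$. The identity is then the first equation of \eqref{TC} together with its Dirichlet condition. The second equation follows in the same way from \eqref{c3} and \eqref{c5}.

From now on we assume the hypotheses of (2). Convergence is meant in $L^2$.

{\bf Step 3. The mean flux and the pressure.} By \eqref{c1}, $\partial_x\av{m_1}$ is bounded in $L^2(\mathbb T)$. Hence $\av{m_1}\to0$.

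Cut $\Omega$ into rectangles whose length in $x$ lies between $\eps$ and $2\eps$. The function $p-\av p$ has mean zero on each of them. Applying Bogovskii's operator on each rectangle gives $\varphi\in H^1_0$ with $\div\varphi=p-\av p$ and $\|\varphi\|_{H^1}\lesssim\|p-\av p\|_{L^2}$. Testing \eqref{c2} with $\bar\varphi$ yields $\|p-\av p\|_{L^2}\lesssim\eps$.

Now integrate the first component of \eqref{c2} against $6y(1-y)$. This shows that the $x$-derivative of $\av{6y(1-y)(p+\eps\Pi_{11})}$ is bounded in $L^2(\mathbb T)$. So this function tends to zero, and $p\to0$.

{\bf Step 4. The momentum.} Decompose orthogonally $m=\nabla^\perp\Psi+\nabla h+ce_1$, with $\Psi\in H^1_0$, $h\in H^1$ and $c$ constant. Then $c\to0$. We test \eqref{c1} with the conjugate of $h-\av h$ and use Poincar\'e's inequality in $y$:
\[
\|\nabla h\|_{L^2}^2=\int m\cdot\nabla\bar h\lesssim\big(\eps+\|\av{m_1}\|_{L^2}\big)\|\nabla h\|_{L^2}.
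\]
Thus $m-\nabla^\perp\Psi\to0$.

For $\psi\in H^3\cap H^2_0$, the field $\nabla^\perp\psi$ is divergence free and vanishes on the walls. Hence \eqref{c2}, \eqref{c4} and \eqref{negl} give
\begin{equation}\label{St}
\int\nabla\Psi\cdot(z\nabla\psi-a\nabla\Delta\psi)=o(1)\|\psi\|_{H^3}.
\end{equation}
Choose $\psi\in H_0^2$ with $\div(z\nabla\psi-a\nabla\Delta\psi)=\Delta\bar\Psi$. This problem is uniformly coercive on $H^2_0$, since $\Re z\ge0$ and $\nabla a=O(\eps)$. In the variables $(x/\eps,y)$ it is posed in a strip of width one. Summing the local elliptic estimates over unit cells gives $\|\psi\|_{H^3}\lesssim\|\nabla\Psi\|_{L^2}$. The left side of \eqref{St} now equals $\|\nabla\Psi\|^2_{L^2}$. Therefore $m\to0$.

{\bf Step 5. The temperature.} By \eqref{c3}, \eqref{c5} and Steps 3 and 4,
\[
\int\th(z\varphi-b\Delta\varphi)=o(1)\|\varphi\|_{H^2}\quad\text{for }\varphi\in H^2\cap H^1_0 .
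\]
Solving $z\varphi-b\Delta\varphi=\bar\th$ gives $\th\to0$. Since $\|R^\perp\|_+\lesssim\eps$, this proves (2).
\end{proof}

\subsection{The inverse of the linearized operator}

For $H\in\X$ with $\|H\|_\infty\le\eps$, define on functions satisfying \eqref{MR}
\[
\A_z^HR=(z+\T)R+(k\eps^2)^{-1}\big(\L R-Q(H,R)-Q(R,H)\big)+M[R].
\]
The last term removes the degeneracy caused by conservation of mass. Indeed, $\A^H_zR=S$ implies
\begin{equation}\label{mass}
(z+[M])[R]=[S].
\end{equation}
The equation $\A^H_zR=S$ is equivalent to $(I-\K_z^H)R=k\eps^2\G_zS$, where
\[
\K_z^HR=\G_z\big(KR+Q(H,R)+Q(R,H)-k\eps^2M[R]\big).
\]
In operator norm, $(\K_z^H)^3=(\G_zK)^3+O(\eps)$. By Lemma \ref{L-G}, $I-(t\K_z^H)^3$ is Fredholm for $0\le t\le1$, and hence so is its factor $I-t\K_z^H$. For fixed $\eps$ and all $z$ with $\Re z\ge-1$ we conclude:
\begin{equation}\label{Fred}
I-\K_z^H\text{ is Fredholm of index }0,\text{ with a uniformly bounded inverse for large }|z|.
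\end{equation}

\begin{lemma}\label{L-inv}
Let $\mathcal Z\subset\{\Re z\ge0\}$ be compact and contain no Rott eigenvalue. There is $c_0>0$ such that, for small $\eps$, $z\in\mathcal Z$ and $\|H\|_\infty\le c_0\eps$, the equation $\A_z^HR=S$ has a unique solution in $\X$, and
\begin{equation}\label{inv}
\|R\|_+\lesssim\|S\|_*,\qquad\|R\|_\infty\lesssim\eps^{-3/2}\|R\|+\eps^2\|\jv^{-1}S\|_\infty .
\end{equation}
If $\|H\|_\infty=o(\eps)$ and $S$ is negligible, then $\|R\|_+\to0$.
\end{lemma}

\begin{proof}
For $z\in\mathcal Z$, the homogeneous system \eqref{TC} has no nonzero solution of mass zero. For $z\ne0$ this is the hypothesis. For $z=0$, \eqref{Rott} forces $p$ to be constant. Then $m=\th=0$, and the mass $\int p/T$ vanishes only if $p=0$.

Let $H=0$, and suppose that $\|R\|_+=1$ and $\|S\|_*\to0$ along a sequence $\eps\to0$. By \eqref{mass}, $[R]\to0$. Lemma \ref{L-cpt}(1) shows that the weak limit is zero, and Lemma \ref{L-cpt}(2) gives a contradiction. This proves the first bound for $H=0$. It extends to $\|H\|_\infty\le c_0\eps$ because
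\begin{equation}\label{Qs}
\|\eps^{-2}Q(H,R)\|_*+\|\eps^{-2}Q(R,H)\|_*\lesssim\eps^{-1}\|H\|_\infty\|R\|_+ .
\end{equation}
Existence follows from \eqref{Fred}. The last assertion follows from \eqref{mass}, \eqref{Qs} and Lemma \ref{L-cpt} in the same way.

Finally write $R=\G_z(KR+\tilde S)$, where $\|\jv^{-1}\tilde S\|_\infty\lesssim\eps\|R\|_\infty+\eps^2\|\jv^{-1}S\|_\infty$. Then $KR=K\G_zKR+K\G_z\tilde S$, and \eqref{KGK} with $\eta$ small gives the second bound.
\end{proof}

\section{Steady states: Proof of Theorem \ref{T1}}

\subsection{The approximate solution}

The diffuse term in \eqref{MR} vanishes for functions odd in $v_1$. So Lemma \ref{L-KL} gives a constant $c_\alpha$ and a decaying solution $\Psi_T$ of $v_2\partial_Y\Psi_T+\L\Psi_T=0$ such that
\begin{equation}\label{creep}
\Psi_T+M(c_\alpha\xi_1-\hat B_1)\quad\text{satisfies \eqref{MR} at }Y=0 .
\end{equation}
By scaling, $c_\alpha$ does not depend on $T$.

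For $\tilde T$ near $T$, the difference $\Psi_T-\Psi_{\tilde T}$ is the decaying part of the solution of a problem of the same type. Its source is $Q(M_T-M_{\tilde T},\Psi_{\tilde T})+Q(\Psi_{\tilde T},M_T-M_{\tilde T})$, and its boundary datum is $O(|T-\tilde T|)$. Applying Lemma \ref{L-KL} with a slightly smaller $\theta$ shows that $\Psi_T$ is Lipschitz in $T$, with
\[
|\Psi_T|+|\partial_T\Psi_T|\lesssim e^{-\sigma Y}M^{2/3}.
\]
Fix a smooth cutoff $\Upsilon$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let $\Psi^\eps$ be the sum of $kT'\Upsilon(y)\Psi_T(y/k\eps,v)$ and its mirror image at $y=1$.

In the interior we put
\begin{align*}
F_2&=M\big(p+mv_1+\tfrac12\th(|\xi|^2-5)-kT'\hat B_1\big),\\
F_3&=M\big(\tilde mv_2-kT^{3/2}\hat A_{12}\partial_ym-kT\hat B_2\partial_y\th\big),
\end{align*}
where
\[
m=kc_\alpha T^{-1/2}T'(1-6y+6y^2),\qquad p=6k^2\mu c_\alpha T^2+p_*,\qquad\tilde m=-\int_0^y\partial_xm .
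\]
The function $\th$ vanishes on the walls and solves $b\,\partial_y^2\th=T'm-\frac25k\kappa(\sqrt T\,T')'$. The constant $p_*$ is fixed by $[F_2]=0$. Since $\av m=0$, $\tilde m$ vanishes on both walls.

We have $v_1\partial_xM=MT'T^{-1/2}B_1$, and therefore
\[
v_1\partial_xM+k^{-1}\L F_2=0,\qquad v_2\partial_yF_2+k^{-1}\L F_3=0 .
\]
The identities $\partial_xm+\partial_y\tilde m=0$ and $p'=a\partial_y^2m$, with the equation for $\th$, say that $v_1\partial_xF_2+v_2\partial_yF_3$ is microscopic. By \eqref{creep}, $F_2+\Psi^\eps$ satisfies \eqref{MR}.

It remains to correct the trace of $F_3$. At $y=0$, every function
\[
\Lambda_0=M\big\{\lambda_0+(\lambda_1\xi_1+\lambda_2(|\xi|^2-4))(1-\alpha\mathbf 1_{v_2>0})\big\}
\]
satisfies \eqref{MR}. Since $\alpha>0$, we can choose $\lambda_1(x)$, $\lambda_2(x)$ and then $\lambda_0(x)$ so that $\Lambda_0$ and $F_3|_{y=0}$ have the same normal fluxes of $v_1$, $|v|^2$ and $v_2$. Both have zero mass flux. With $\Lambda=\Lambda_0-F_3|_{y=0}$, the function $v_2\Lambda$ is thus microscopic. Let $\Lambda^\eps$ be $\Upsilon(y/\eps)\Lambda$ plus the analogous term at $y=1$. Then
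\[
F_a=M+\eps^2(F_2+\Psi^\eps)+\eps^3(F_3+\Lambda^\eps)
\]
satisfies \eqref{MR}, and $\|F_a-M\|_\infty\lesssim\eps^2$.

The residual $\mathcal E=\T F_a-(k\eps^2)^{-1}Q(F_a,F_a)+M[F_a-M]$ consists of the following terms, whose sizes are given in units of $\jv W^{2/3}$:
\begin{itemize}
\item the microscopic terms $\eps^2(v_1\partial_xF_2+v_2\partial_yF_3)$ and $-(k\eps^2)^{-1}Q(F_a-M,F_a-M)$, of size $\eps^2$;
\item the microscopic term $\eps^2v_2\partial_y\Lambda^\eps+\eps k^{-1}\L\Lambda^\eps$, of size $\eps$, supported within $\eps$ of the walls;
\item the term $\eps^2v_1\partial_x\Psi^\eps$, of size $\eps^2e^{-cy(1-y)/\eps}$;
\item terms of size $\eps^3$.
\end{itemize}
Hence $\eps^{-5/2}\mathcal E$ is negligible and $\|\jv^{-1}\mathcal E\|_\infty\lesssim\eps$.

\subsection{Existence and uniqueness}

Let $H=F_a-M$. By \eqref{mass}, $F_a+R$ is a steady solution of mass $[M]$ if
\[
\A_0^HR=-\mathcal E+(k\eps^2)^{-1}Q(R,R).
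\]
Use the norm $N(R)=\eps^{-5/2}\|R\|_++\eps^{-1}\|R\|_\infty$. Lemma \ref{L-inv} with $\mathcal Z=\{0\}$, \eqref{Qs} and Lemma \ref{L-col}(3) give
\[
N\big((\A_0^H)^{-1}\mathcal E\big)\to0,\qquad N\big((\A_0^H)^{-1}\eps^{-2}Q(R,\tilde R)\big)\lesssim N(R)N(\tilde R).
\]
The contraction principle gives a real solution with $N(R)\to0$. Then $F^\eps=F_a+R$ has the stated bound and expansion.

If $F$ and $\tilde F$ are two steady solutions as in the theorem, then $\A_0^H(F-\tilde F)=0$ with $H=\frac12(F+\tilde F)-M$. So $F=\tilde F$. The next lemma completes the proof of Theorem \ref{T1}.

\subsection{Positivity}

\begin{lemma}\label{L-pos}
There is $\eta>0$, independent of $\eps$, such that every real solution of \eqref{BE}--\eqref{MR} on $(-\infty,t_0]$ with $\sup_t\|F-M\|_\infty\le\eta$ is nonnegative.
\end{lemma}

\begin{proof}
Let $F_-$ be the negative part and $\delta=\sup_t\|F_-\|_\infty$. It is supported in $|v|\ge N$, where $N\to\infty$ as $\eta\to0$. For small $\eta$, the collision frequency of $F$ is at least $\nu/2$ and its outgoing flux is positive. Since $F_+\le M+\eta W^{2/3}$, Lemma \ref{L-col}(1) and (3) give
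\[
k\eps^2(\partial_t+\T)F_-+\tfrac\nu2F_-\le\mathbf 1_{|v|\ge N}\big(Q^+(F_+,F_-)+Q^+(F_-,F_+)\big)\lesssim(N^{-1}+\eta)\delta\jv W^{2/3}.
\]
On the walls, $F_-(v)\le F_-(v_1,-v_2,v_3)$ for incoming $v$. Integrate backwards along specularly reflected characteristics and use \eqref{dW}. This gives $\delta\lesssim(N^{-1}+\eta)\delta$, so $\delta=0$.
\end{proof}

\section{Convergence of the spectrum: Proof of Theorem \ref{T2}}

Let $H=F^\eps-M$. By \eqref{mass} and \eqref{Fred}, a point $z$ with $\Re z\ge0$ is an eigenvalue of $F^\eps$ exactly when $I-\K_z^H$ is not invertible. Part (1) is therefore contained in Lemma \ref{L-inv}.

For $\Re z>0$ we have $\Re\av{H_a}=\Re z\,\av{|H_a|^2}+a\av{|\partial_yH_a|^2}>0$. So \eqref{Rott} is a regular differential equation, holomorphic in $z$. For large real $z$ it is coercive, since $0\le zH_a,zH_b\le1$ and $z\av{H_a}\to1$. The Rott eigenvalues in $\Re z>0$ are thus isolated.

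Let $z_0$ be one of them, and let $\Gamma\subset\{\Re z>0\}$ be a small circle around $z_0$. Let $U\ne0$ be built as in Lemma \ref{L-cpt} from a solution of the homogeneous system \eqref{TC} at $z_0$. The third equation gives $[U]=0$. For $z\in\Gamma$, the only solution of \eqref{TC} with source $U$ is $U/(z-z_0)$.

By Lemma \ref{L-inv}, $R^\eps(z)=(\A^H_z)^{-1}U$ is bounded in $\|\cdot\|_+$, uniformly on $\Gamma$, and it has mass zero. By \eqref{Qs}, the terms containing $H$ form a negligible source. Lemma \ref{L-cpt}(1) gives $\P R^\eps(z)\rightharpoonup U/(z-z_0)$, and hence
\[
\oint_\Gamma\P R^\eps(z)\d z\rightharpoonup2\pi iU\neq0 .
\]
For small $\eps$, $R^\eps$ cannot be holomorphic inside $\Gamma$. So $F^\eps$ has an eigenvalue there. \qed

\section{Instability and oscillations: Proof of Theorem \ref{T3}}

\subsection{An unstable Rott eigenvalue}

Put $\varpi=\sqrt{\mathrm{Pr}}$.

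\begin{lemma}\label{L-Kr}
Let $T$ be even. Let $p_0$ be a real Dirichlet eigenfunction on $(0,\pi)$,
\[
-(Tp_0')'=\lambda p_0,\qquad\lambda=\tfrac35\omega^2,\quad\omega>0,
\]
and set $I_1=\int_0^\pi T^{7/4}p_0'^2$ and $I_2=\lambda\int_0^\pi T^{3/4}p_0^2$. As $k\to0$, there is a Rott eigenvalue $z=i\omega+O(\sqrt k)$ with
\begin{equation}\label{rate}
\Re z=C\sqrt k\,\big\{2(1-\varpi)I_2-(3\varpi^2+3\varpi+4)I_1\big\}+O(k),\qquad C>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z$ be near $i\omega$. We have $zH_a=1-\cosh(\ell(y-\frac12))/\cosh(\ell/2)$, where $\ell=\sqrt{z/a}$ and $\Re\ell\gtrsim k^{-1/2}$, and similarly for $H_b$. Put $f=2\sqrt{b/z}$. Up to errors that are exponentially small in $k^{-1/2}$,
\[
z\av{H_a}=1-\varpi f,\qquad z\av{H_b}=1-f,\qquad z^2\av{H_aH_b}=1-\varpi f-\frac f{1+\varpi}.
\]
With the same errors in the coefficients, $zT$ times \eqref{Rott} reads
\begin{equation}\label{thin}
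\big(T(1-\varpi f)p'\big)'-\frac{fT'}{1+\varpi}p'-\frac{z^2}5(3+2f)p=0 .
\end{equation}
We solve \eqref{Rott} in $H^1_0(0,\pi)$. Odd extension then gives a solution on $\mathbb T$.

For $k=0$ and $z=i\omega$, the operator in \eqref{thin} is symmetric and its kernel is spanned by $p_0$. The Lyapunov--Schmidt reduction gives the holomorphic scalar equation
\[
\tfrac65i\omega(z-i\omega)\int p_0^2=\int f\Big(\varpi Tp_0'^2-\frac{T'p_0p_0'}{1+\varpi}+\frac23\lambda p_0^2\Big)+O(k+|z-i\omega|^2).
\]
Here $f$ may be evaluated at $z=i\omega$, where it equals $c\sqrt k\,e^{-i\pi/4}T^{3/4}$ with $c>0$. Testing the equation for $p_0$ with $T^{3/4}p_0$ gives $\int T^{3/4}T'p_0p_0'=\frac43(I_2-I_1)$. By Rouch\'e's theorem there is a root
\[
z=i\omega+c'\sqrt k\,e^{-3\pi i/4}\,\frac{(3\varpi^2+3\varpi+4)I_1-2(1-\varpi)I_2}{3(1+\varpi)}+O(k),\qquad c'>0 .
\]
Its real part is \eqref{rate}.
\end{proof}

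Now take $T=\tau+\sin^2x$, and let $p_0$ be the first eigenfunction. It is symmetric about $\pi/2$, and we normalize $p_0(\pi/2)=1$. On $(0,\pi/2)$, the function $Tp_0'=\lambda\int_x^{\pi/2}p_0$ is positive, decreasing and at most $\lambda\pi/2$. Since $T$ increases there, $p_0$ is concave, so $p_0\ge2x/\pi$. Therefore, with absolute constants,
\[
I_1\lesssim\lambda^2\int_0^{\pi/2}(\sin x)^{-1/2}\d x\lesssim\lambda^2,\qquad I_2\gtrsim\lambda .
\]
The test function $\min(1,x/\sqrt\tau,(\pi-x)/\sqrt\tau)$ shows that $\lambda\lesssim\sqrt\tau$. Hence $I_2/I_1\to\infty$ as $\tau\to0$. By Lemma \ref{L-Pr}, $\varpi<1$. So \eqref{rate} is positive when $\tau$ is small and then $k$ is small.

Fix such $\tau$ and $k$. Then fix $\eps$ so small that $F^\eps$ has an eigenvalue with positive real part, by Theorem \ref{T2}, and that Theorem \ref{T1} applies to every $T_s$. From here on, constants may depend on $\eps$.

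\subsection{Nonlinear instability}

Let $\K_z=\K_z^H$ with $H=F^\eps-M$. By \eqref{Fred} and the analytic Fredholm theorem, there are finitely many eigenvalues in $\Re z\ge0$. Let $z$ be one of maximal real part and $\Phi$ an eigenfunction, taken real if $z$ is real. Put $z_{jl}=jz+l\bar z$ for integers $j,l\ge0$. For $j+l\ge2$, the operators $(I-\K_{z_{jl}})^{-1}$ are uniformly bounded.

We seek $R=\sum_{j+l\ge1}R_{jl}e^{z_{jl}t}$ with $R_{10}=r\Phi$, $R_{01}=r\bar\Phi$ and
\[
R_{jl}=(I-\K_{z_{jl}})^{-1}\G_{z_{jl}}\sum_{j',l'}Q(R_{j'l'},R_{j-j',\,l-l'}),\qquad j+l\ge2 .
\]
For small $r>0$ this is a contraction in $\ell^1(\X)$, by Lemma \ref{L-col}(3). The sum $R$ is real and $O(r)$ for $t\le0$, and each coefficient has mass zero by \eqref{mass}. Thus $F^\eps+R$ solves \eqref{BE}--\eqref{MR}. It is nonnegative by Lemma \ref{L-pos}. Since $R=2r\Re(e^{zt}\Phi)+O(e^{2t\Re z})$, part (1) follows.

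\subsection{The first loss of stability}

Let $F_s$ be the steady state for $T_s$, and $\K_{z,s}$ the corresponding operator. By Lemma \ref{L-inv}, $I-\K_{0,s}$ is invertible for all $s\in[0,1]$. The analytic implicit function theorem and the uniqueness in Theorem \ref{T1} show that $F_s\in\X$ is analytic in $s$. Hence $\K_{z,s}$ is analytic in $(z,s)$.

By \eqref{Fred}, the eigenvalues with $\Re z\ge0$ are bounded uniformly in $s$. Near any one of them, choose $J^-:\X\to\C^d$ and $J^+:\C^d\to\X$ such that $I-\K_{z,s}+J^+J^-$ is invertible. The nearby eigenvalues are then the zeros of $\det E$, where
\begin{equation}\label{E}
E(z,s)=I-J^-(I-\K_{z,s}+J^+J^-)^{-1}J^+ .
\end{equation}
In particular they persist when $s$ varies, and are locally given by convergent Puiseux series in $s$.

{\bf Step 1. For $s=0$ there is no eigenvalue with $\Re z\ge0$.} Here $F_0=M$ is a global Maxwellian. An eigenfunction satisfies
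\[
R=\G_z\mathbf 1_{|v|\ge N}KR+\G_z\mathbf 1_{|v|<N}KR .
\]
As $M$ does not depend on $x$, the bound for $\G_z$ also holds with the weight $M^{2/3}$. For large $N$ the first operator is a contraction for both weights, and the second term is $O(M^{2/3})$. Hence $R=O(M^{2/3})$.

We may thus repeat the computation of Lemma \ref{L-en} with $W$ replaced by $M$. There are no error terms, so $R^\perp=0$ and $R^\partial=0$. Then $R$ has the form \eqref{P}, $m$ and $\th$ vanish on the walls, and $(z+\T)R=0$. The terms of degree three, two and one in $v$ give in turn $\th=0$, $m=0$ and $p$ constant. Since $[R]=0$, we get $R=0$.

{\bf Step 2. An isolated crossing.} Let $s_0$ be the infimum of those $s$ for which $F_s$ has an eigenvalue with positive real part. By Step 1 and part (1), $0<s_0<1$. There is no such eigenvalue for $s\le s_0$.

Let $\Sigma$ be the closed set of $s$ for which there is a purely imaginary eigenvalue. Then $s_0\in\Sigma$ and $0\notin\Sigma$. By the Puiseux expansions, $\Sigma$ is a finite union of points and intervals. We claim that $s_0$ is isolated in $\Sigma$.

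Otherwise $s_0$ lies in a maximal interval $[s_1,s_2]\subset\Sigma$ with $0<s_1<s_2$. There are then an integer $q$ and a holomorphic germ $\varphi$ such that $\varphi(t)$ is an eigenvalue at $s=s_1+t^q$, and $\varphi(t)$ is imaginary for small $t>0$. Consequently $\varphi(\bar t)=-\overline{\varphi(t)}$. If $t^q<0$, then $\varphi(t)$ and $\varphi(\bar t)$ are eigenvalues for the same $s<s_1\le s_0$, and their real parts are opposite. Neither real part is positive, so both vanish. This contradicts the maximality of the interval.

Let $i\omega$ be an eigenvalue at $s_0$. For $s$ slightly larger than $s_0$, the number $c(\omega)$ of zeros of $\det E(\cdot,s)$ near $i\omega$ with positive real part is constant, by the claim. By the definition of $s_0$, $c(\omega_0)>0$ for some $\omega_0$. Zero is never an eigenvalue, and the eigenvalues are symmetric under conjugation. So we may take $\omega_0>0$.

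\subsection{The periodic solutions}

We seek $F=F_s+\sum_{n\in\mathbb Z}R_ne^{in\omega t}$ with $(R_n)\in\ell^1(\X)$ and $R_{-n}=\bar R_n$. It suffices to solve
\begin{equation}\label{per}
(I-\K_{in\omega,s})R_n=\G_{in\omega}\sum_lQ(R_l,R_{n-l}),\qquad n\ge0,
\end{equation}
because \eqref{mass} then gives $[R_n]=0$. Let $\mathcal N$ be the finite set of $n\ge1$ for which $in\omega_0$ is an eigenvalue at $s_0$. For $n\in\mathcal N$ take $J_n^\pm$ and $E_n$ as in \eqref{E}. For the other $n$ put $J_n^\pm=0$. Let
\[
D=\{|\omega-\omega_0|\le\eta',\ |s-s_0|\le\eta\},\qquad0<\eta\ll\eta'\ll1 .
\]
By \eqref{Fred}, the operators $(I-\K_{in\omega,s}+J_n^+J_n^-)^{-1}$ are bounded on $D$, uniformly in $n$. Each of them is continuous on $D$.

For small $\zeta=(\zeta_n)_{n\in\mathcal N}$, the contraction principle solves
\[
R_n=(I-\K_{in\omega,s}+J_n^+J_n^-)^{-1}\Big(J_n^+\zeta_n+\G_{in\omega}\sum_lQ(R_l,R_{n-l})\Big).
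\]
The solution is $O(|\zeta|)$ in $\ell^1(\X)$, continuous in $(\omega,s,\zeta)$, and equivariant under time translations. It solves \eqref{per} if
\[
f_n:=\zeta_n-J_n^-R_n=E_n(in\omega,s)\zeta_n+O(|\zeta|^2)
\]
vanishes for all $n\in\mathcal N$.

By Step 2 above, $\det E_n(in\omega,s)\ne0$ on $\partial D$. To compute its winding number, consider $\det E_n(\sigma+in\omega,s)$ on the surface of the box $\{0\le\sigma\le\eta'\}\times D$. Its zeros lie only in the interiors of the two faces $\sigma=0$ and $s=s_0+\eta$. The winding numbers along the boundaries of these two faces therefore agree up to orientation. By the argument principle, the second one is $c(n\omega_0)$.

So, for one orientation of $\partial D$, the winding numbers are $c(n\omega_0)\ge0$, and $c(\omega_0)>0$. Lemma \ref{L-top} gives a zero of $f$ in $D\times\{|\zeta|=r\}$ for every small $r>0$. At such a zero $R_n\neq0$ for some $n\ge1$, so $F$ is periodic and not constant in time. It is nonnegative by Lemma \ref{L-pos}. Letting $\eta',\eta,r\to0$ proves part (2). \qed

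\section{Auxiliary results: Proofs of Lemmas \ref{L-col}--\ref{L-top}}

\subsection{The collision operator: Proof of Lemma \ref{L-col}}

We use Grad's classical estimates; see \cite[Chapter 3]{Gla} and \cite[Lemma 3]{Guo}. The kernel of $K_M=M^{-1/2}KM^{1/2}$, and that of its gain part, are bounded by
\[
C\big(|v-u|+|v-u|^{-1}\big)\exp\Big(-\frac{|v-u|^2}{8T}-\frac{(|v|^2-|u|^2)^2}{8T|v-u|^2}\Big).
\]
One has $\int\mathbf k\d u\lesssim\jv^{-1}$ for every $c>0$. The symmetric operator $\nu-K_M$ is coercive in $L^2(\jv\d v)$ on the orthogonal complement of $\sqrt M\operatorname{span}\{1,v,|v|^2\}$.

(1) The exponent above is at most $-\big||v|^2-|u|^2\big|/4T$. As a function of $|v|^2$, $-\log W$ has derivative between $1/2T_*$ and $1/2T$. So, for each of the weights $w$, the derivative of $\log(w/\sqrt M)$ has modulus at most $(1-c)/4T$. This proves (1).

(2) If $\P R=M\phi$ and $H$ is microscopic, then $(H,\P R)=\int H\bar\phi\,(M-W)/W$. The first bound follows from $(W-M)/\sqrt W\le\eps^2\sqrt G$.

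Next, $W/M\to1$ locally uniformly. By (1) and Schur's test, $W^{-1/2}KW^{1/2}\to K_M$ in operator norm on $L^2$. The function $R^\perp/\sqrt W$ is orthogonal to $\sqrt W\operatorname{span}\{1,v,|v|^2\}$, and $\sqrt W-\sqrt M\le\eps^2\sqrt G$. Hence $\Re(\L R^\perp,R^\perp)\ge c|R^\perp|_+^2$. The first bound with $H=\L R^\perp$ finishes the proof.

(3) We have $W/G=C(x)e^{-\beta(x)|v|^2}+\eps^4$ with $\beta>0$. Conservation of energy therefore gives $W(v')W(v'_*)\lesssim W(v)G(v_*)$. Also $W(v_*)\lesssim G(v_*)$. The pointwise bounds follow. By the Cauchy--Schwarz inequality and the collisional change of variables,
\[
|Q(F,H)|_-^2\lesssim\iint|v-v_*|\,\frac{|F(v)|^2}{W(v)}\frac{|H(v_*)|^2}{W(v_*)}\d v\d v_*\lesssim|F|_+^2|H|_+^2 .
\]
The last bound holds because $\int\jv W^{1/3}\d v\lesssim1$.

(4) Fix a value $T_1$ of the temperature and $\frac12<\theta<1$. By (1) and the Fredholm alternative, $\L$ at $T_1$ is an isomorphism from the microscopic functions of size $O(M_{T_1}^\theta)$ onto those of size $O(\jv M_{T_1}^\theta)$. Between these fixed spaces, $\L$ is analytic in $T$ near $T_1$, and hence so is its inverse. \qed

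\subsection{The Prandtl number: Proof of Lemma \ref{L-Pr}}

Let $U,V$ be independent standard Gaussian vectors, and $U'=|U|\sigma$ with $\sigma$ uniform on $\mathbb S^2$ and independent of them. For a function $g$, put
\[
\delta g=\sum_\pm\Big(g\big(\tfrac{V\pm U}{\sqrt2}\big)-g\big(\tfrac{V\pm U'}{\sqrt2}\big)\Big).
\]
Hard sphere scattering is isotropic, so $\E[g\mathbf Lg]=c\,\E[|U|(\delta g)^2]$ for a constant $c>0$. We have
\[
\delta A_{ij}=U_iU_j-U_i'U_j',\qquad\delta B_1=\tfrac1{\sqrt2}\sum_{j=1}^3V_j\,\delta A_{1j}.
\]
Let $d_\pm=\E[|U|^{\pm1}(\delta A_{12})^2]=\frac2{15}\E|U|^{4\pm1}$. Since $\E|U|^3=8\sqrt{2/\pi}$ and $\E|U|^5=48\sqrt{2/\pi}$, we get $d_+d_-=3072/(225\pi)$.

By isotropy, $\E[B_1\mathbf LB_1]=\frac c2(\frac43+2)d_+=\frac53cd_+$. As $\E B_1^2=\frac52$, the Cauchy--Schwarz inequality gives
\[
\kappa\ge\frac{(\E B_1^2)^2}{\E[B_1\mathbf LB_1]}=\frac{15}{4cd_+}.
\]
For every $g$, symmetry gives $\E[\delta g\,\delta A_{12}]=4\E[g(\frac{V+U}{\sqrt2})U_1U_2]=2\E[gA_{12}]$. With $g=\hat A_{12}$, the Cauchy--Schwarz inequality gives $4\mu^2\le(\mu/c)d_-$, that is, $\mu\le d_-/4c$. Therefore $\mathrm{Pr}\le d_+d_-/6=512/(225\pi)$. \qed

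\subsection{The transport operator: Proof of Lemma \ref{L-G}}

In the variables $Z=(x/k\eps^2,y/k\eps)$, the equation is
\[
k\eps^2zR+(v_1,v_2)\cdot\nabla_ZR+\nu R=H .
\]
By \eqref{dW}, $W^{-2/3}R$ is damped along characteristics at a rate at least $c\jv$. So the problem with prescribed incoming data obeys the stated bound, and a crossing of the channel costs a factor $e^{-c/\eps}$. The reflection operator is bounded in the weighted supremum norm. Thus the series over successive reflections converges and defines $\G_z$. The terms with two or more reflections have norm $O(e^{-c/\eps})$. The series also converges uniformly for $s$ in a small complex neighbourhood of $[0,1]$, which gives analyticity.

We turn to \eqref{KGK}. Cutting off the kernel in Lemma \ref{L-col}(1) near the diagonal and at large velocities gives
\[
\|KH\|_\infty\le\eta\|H\|_\infty+C_\eta\sup_Z\int_{|v|\le N_\eta}|H|\d v .
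\]
Apply this to the terms of $H=\G_zKR$ with at most one reflection. The flux in the diffuse term can also be restricted to bounded velocities, at the cost of an arbitrarily small multiple of $\|R\|_\infty$. It remains to bound, for fixed $N$ and uniformly in $Z$,
\begin{equation}\label{avg}
\int_{|v|\le N}\int_0^\infty e^{-ct}|KR|\big(Z-t(v_1,v_2),v\big)\d t\d v .
\end{equation}
Here $KR$ is extended by one mirror reflection across each wall, and by zero beyond.

The kernels of $K$ at $(x,v)$, $|v|\le N$, form a compact subset of $L^1(G^{2/3}\d u)$. So, for each $\eta'>0$, there are finitely many $\psi_i\in C_c$ with
\[
|KR|\le\eta'\|R\|_\infty+\sum_i\Big|\int R\psi_i\d u\Big|\qquad\text{for }|v|\le N .
\]
In \eqref{avg}, the times outside $[\eta',1/\eta']$ contribute at most $C_N\eta'\|R\|_\infty$. For the other times, the map $(v_1,v_2)\mapsto Z-t(v_1,v_2)$ has Jacobian at least $\eta'^2$ and bounded multiplicity. We apply the Cauchy--Schwarz inequality and $\d Z=k^{-2}\eps^{-3}\d x\d y$, and obtain \eqref{KGK}.

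Now fix $\eps$, and let $R=\G_zH$ with $\|H\|_\infty\le1$. Cut $R$ off near the walls. The result $g$, as well as $(z+\T)g$, is bounded on bounded sets of velocities, uniformly in $z$. Take the Fourier transform in $(x,y)$, on which $\T$ acts as multiplication by $iv\cdot\zeta$ for a dual vector $\zeta$. We have
\[
\int_{|v|\le N}\frac{\d v}{1+|z+iv\cdot\zeta|^2}\lesssim\frac1{1+|z|+|\zeta|}.
\]
Thin strips along the walls contribute little, since $R$ is bounded. It follows, as in \cite{GLPS}, that the map $H\mapsto\int\psi_i\G_zH\d v$ is compact from $\X$ to $L^2(\Omega)$, and that its norm tends to zero as $|z|\to\infty$.

Combining this with \eqref{KGK} gives
\[
\|(\G_zK)^3R\|_\infty\le\tfrac18\|R\|_\infty+\|\mathcal C_zR\|_{L^2},
\]
where $\mathcal C_z$ is compact and tends to zero in norm as $|z|\to\infty$. This gives the bound for large $|z|$. It also shows that $I-t(\G_zK)^3-J$ has closed range and finite-dimensional kernel. These operators are connected to the identity within this class, so they are Fredholm of index zero. \qed

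\subsection{The Knudsen layer: Proof of Lemma \ref{L-KL}}

We follow \cite{BCN}. First solve on $0<Y<\ell$, with $\ell$ large and specular reflection at $Y=\ell$. In this proof, velocity norms are taken with $M$ in place of $W$. Among functions odd in $v_1$, the null space of $\L$ is spanned by $v_1M$. Since $\alpha>0$ and $S$ is microscopic, the energy identity gives
\[
\int_0^\ell|\Phi^\perp|_+^2\d Y+\int|v_2|\frac{|\Phi(0,v)|^2}M\d v\le C .
\]
For zero data the left side vanishes, and then $\Phi=0$. The proof of Lemma \ref{L-G} applies on an interval with the weight $e^{-\sigma Y}M^\theta$, for small $\sigma\ge0$. So the Fredholm alternative gives existence.

The stress $\int v_1v_2\Phi\d v$ is constant and vanishes at $Y=\ell$. Hence
\[
\partial_Y\int v_2\hat A_{12}\Phi\d v=\int\hat A_{12}S\d v .
\]
Since $\int v_2\hat A_{12}v_1M\d v=\mu\ne0$, we can choose $m_w$ so that $\Psi=\Phi-m_wv_1M$ satisfies $\int v_2\hat A_{12}\Psi(\ell,v)\d v=0$. Then $|m_w|\le C$ and $|\P\Psi|_0\lesssim|\Psi^\perp|_0+e^{-\sigma_0Y}$.

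As $|v_2|\le\jv$, the energy identity for $\Psi$ with the weight $e^{2\sigma Y}$ gives $\int e^{2\sigma Y}|\Psi|_+^2\d Y\le C$ for small $\sigma$. The analogue of \eqref{KGK} turns this into the pointwise bound, uniformly in $\ell$. A weak-$*$ limit as $\ell\to\infty$ solves the problem. Uniqueness follows from the energy identity, since $v_1M$ carries no energy flux at infinity. \qed

\subsection{The topological lemma: Proof of Lemma \ref{L-top}}

Let $n_1,\dots,n_d\ge1$ be the weights of the coordinates. Since $\det$ identifies $\pi_1(GL(d_n,\C))$ with $\mathbb Z$, the boundary map is homotopic to $f_0=(e^{iw_j\varphi}\zeta_j)_j$. Here $\varphi$ is an angle on $\partial D$, and the integers $w_j\ge0$ are not all zero.

Suppose that $f$ has no zero. We glue the homotopy to $f$, smooth, and average over the group. This gives a smooth nonvanishing equivariant map on $D\times\mathbb S$, with $D$ now a disc, which equals $f_0$ on the boundary. We still call it $f$.

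Let $V$ generate the action, and put $\beta=\Im\sum_j\bar\zeta_j\mathrm d\zeta_j\big/\sum_jn_j|\zeta_j|^2$ on $\C^d\setminus\{0\}$. Then $\beta(V)=1$. Both $V$ and the radial field lie in the kernel of $\mathrm d\beta$, so $(\mathrm d\beta)^d=0$. On $D\times\mathbb S$ let $\gamma=f^*\beta$ and
\[
\Theta=\sum_{j=0}^{d-1}(\mathrm d\gamma)^j\wedge(\mathrm d\beta)^{d-1-j}.
\]
Then
\[
\mathrm d(\beta\wedge\gamma\wedge\Theta)=(\gamma-\beta)\wedge\mathrm d\beta\wedge\Theta+\beta\wedge\big((\mathrm d\beta)^d-(\mathrm d\gamma)^d\big).
\]
The second term is zero. The first is of top degree and is annihilated by $V$, so it is zero too. By Stokes' theorem, $\int_{\partial D\times\mathbb S}\beta\wedge\gamma\wedge\Theta=0$.

On the boundary, however, $\gamma=\beta+h\,\mathrm d\varphi$ with $h=\sum w_j|\zeta_j|^2/\sum n_j|\zeta_j|^2$. The integral therefore equals $\pm2\pi d\int_{\mathbb S}h\,\beta\wedge(\mathrm d\beta)^{d-1}$. It is nonzero, because $h\ge0$, $h\not\equiv0$, and $\beta$ is a contact form on $\mathbb S$. This is a contradiction. \qed

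\end{document}
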